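# Tracy–Widom fluctuations of the KMP model beyond the KPZ window

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Kipnis–Marchioro–Presutti (KMP) process started from a unit of energy at the origin. We prove that the logarithm of the energy at site $x$ and time $t$ has GUE Tracy–Widom fluctuations, with explicit centering and scale, whenever $t^{3/4}\ll x\le t^{15/17-\delta}$. For any nondegenerate symmetric redistribution law, we obtain the same limit for the energy to the right of $x$ when $t^{3/4}\ll x\le t^{6/7-\delta}$. The proof places the model between two exactly solvable stochastic flows, in the sense of Laplace transforms.

## 1. Introduction

In the model of Kipnis, Marchioro and Presutti [KMP], each site of $\mathbb Z$ carries an energy $\eta(t,x)$. At rate one, two neighbours pool their energies and split the total at random. Barraquand and Casini [BCa] observed that the energies are the transition probabilities of a random walk in a space-time random environment (RWRE). Using a theorem of Parekh [Par], they deduced that the energy field converges, as a random distribution, to the exponential of the Kardar–Parisi–Zhang (KPZ) equation at distance $x\asymp t^{3/4}$. They conjectured that $\log\eta(t,x)$ has Tracy–Widom fluctuations when $x=vt$ and $0<|v|<1$.

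We prove that Tracy–Widom fluctuations appear as soon as $x\gg t^{3/4}$, and that they persist at least up to $x=t^{15/17-\delta}$ (Theorem 3.1). The result concerns the energy of a single site. For the original model, where the splitting is uniform, it reads
$$\log\eta(t,x)=-\frac{x^2}{2t}-\frac{x^6}{12t^5}-\frac12\log t+\Big(\frac{x^4}{2t^3}\Big)^{1/3}\chi_{t,x},$$
where $\chi_{t,x}$ converges to the GUE Tracy–Widom law. Theorem 3.2 treats general splitting laws. We do not reach the scale $x=vt$, where the conjecture remains open.

The proof compares the KMP model with the solvable harmonic model of [FGK, FFG]. We pair one evolution with the other through a function on which both generators act explicitly. Their difference is a sum over bonds, and a small change of the harmonic parameter gives each term either sign on average. This average involves only the solvable model. From the KMP model we need little more than the preservation of monotone profiles.

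### Tracy–Widom limits for random walks in random environment

The role of the scale $t^{3/4}$ was predicted in [LDT, BLD] and established in [DDP, Par]. Below it the fluctuations are Gaussian [DP]. Above it, a Tracy–Widom limit is expected for general models. This is listed as an open problem in [Par] and more recently in [DPS].

Such limits are known at linear scale for solvable models, namely the Beta RWRE [BCo, Kor, OPR] and sticky Brownian motions [BR]. They are also known for perturbations of the Beta RWRE [OPR], and near a coordinate axis in static environments [GRSZ]. In the present work the environment has a fixed law, which is not close to a solvable one. Our method is nearest in spirit to the Lindeberg comparisons of [KQ, Ran] for polymers at intermediate disorder.

### Outline

Section 2 defines the two flows and Section 3 states the results. Section 4 proves the comparison for spatially smoothed observables. Section 5 gives estimates below the KPZ scale, which are used in Section 6 to remove the smoothing. Appendix A contains the asymptotic analysis of the harmonic flow.

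## 2. Two stochastic flows

### 2.1. The KMP model

**Definition 2.1.** Let $B\in[0,1]$ be a random variable with $B\overset{d}{=}1-B$ and $0<\operatorname{Var}B<1/4$. Define $\alpha>0$ by
$$\mathbb E(2B-1)^2=\frac1{2\alpha+1}.$$
Each bond of $\mathbb Z$ rings at rate one. When $(y,y+1)$ rings, a fresh copy of $B$ is drawn, and the sites $y$ and $y+1$ receive the fractions $B$ and $1-B$ of their total energy. We start from $\eta(0,\cdot)=\mathbf 1_{\{0\}}$. The *KMP model* is the case $B\sim\mathrm{Beta}(\alpha,\alpha)$.

For the KMP model, i.i.d. $\mathrm{Gamma}(\alpha)$ energies are stationary. For any $B$, as in [BCa], linearity gives $\eta(t,x)=K_{0,t}(0,x)$, where $(K_{s,t})$ is a flow of random Markov kernels with independent increments. Set
$$Q(t,x)=\sum_{y\ge x}\eta(t,y),\qquad \theta_t(x)=\sum_{y\le0}K_{-t,0}(x,y).$$
The process $\theta_t$ is Markov. A ring of $(y,y+1)$ replaces both $\theta(y)$ and $\theta(y+1)$ by $B\theta(y)+(1-B)\theta(y+1)$. These are the hidden temperature dynamics of [DFG, GRT].

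### 2.2. The harmonic flow

**Definition 2.2.** Let $0<\epsilon<a$. A *step* $S$ is the following random kernel. Draw one uniform sign $\iota\in\{\pm1\}$ and i.i.d. variables $U_y\sim\mathrm{Beta}(\epsilon,a-\epsilon)$, and put
$$SG(y)=(1-U_y)G(y)+U_yG(y+\iota).$$
Independent steps are performed at intervals of time $\epsilon/a$. As $\epsilon\to0$, the $n$-point motions converge to Markov chains with bounded rates. Hence the kernels converge in law to a flow $K^a$, the *harmonic flow*. We define $\theta^a_t$ from $K^a$ as above.

Let $\psi$ be the digamma function and $\Psi(z)=\psi(z+a)-\psi(z)$. Define $\Lambda_a$ by $\Lambda_a(\Psi(z))=-\frac a2\Psi'(z)$. With $b=a^{-2}$ and $w=a/(z+\frac{a-1}2)$, Stirling's series gives
$$\Psi=w+\tfrac{1-b}{12}w^3+\tfrac{(1-b)(3-7b)}{240}w^5+O(w^7),\qquad \Lambda_a=\tfrac12w^2\,\tfrac{d\Psi}{dw}.$$
Therefore
$$\Lambda_a(k)=\tfrac12k^2+\tfrac{1-b}{24}k^4+\tfrac{(1-b)(1-19b)}{720}k^6+O(k^8).$$
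For small $v>0$, let $I_a(v)=vk-\Lambda_a(k)$, where $k$ is the small solution of $\Lambda_a'(k)=v$. This function is convex, $I_a'(v)=v+O(v^3)$, and
$$I_a(v)=\frac{v^2}2-\frac{1-a^{-2}}{24}v^4+\frac{1-a^{-4}}{80}v^6+O(v^8).\tag{2.1}$$

Throughout the paper, $\chi$ has the GUE Tracy–Widom law $F_{\rm GUE}$, the site $x$ is a positive integer, and
$$\lambda=\frac xt,\qquad \sigma=\Big(\frac{\lambda^4t}{2\alpha^2}\Big)^{1/3}.$$

**Proposition 2.3.** *As $a\to\alpha$, $\lambda\to0$ and $\sigma\to\infty$,*
$$\frac{\log(\theta^a_t(x)/\lambda)+tI_a(\lambda)}{\sigma}\Longrightarrow\chi .$$
*Once $|a-\alpha|$, $\lambda$ and $1/\sigma$ are small enough, the left side exceeds $s\ge0$ with probability at most $Ce^{-cs}$, where $C,c>0$ depend only on $\alpha$.*

The proof is in Appendix A.

### 2.3. Common properties

The following facts hold for both flows. The mean of $\eta(t,\cdot)$ is the kernel $p_t$ of the rate one simple random walk, whose semigroup we denote by $P_t$. By translation and reflection invariance, $\theta_t(x)\overset d=Q(t,x)$.

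Each update preserves monotonicity, so $\theta_t$ is nonincreasing. Consequently, for any site $y$ determined by $\theta_t$,
$$\theta_{t+\tau}(x')\ge\theta_t(y)\sum_{y'\le y}K_{-t-\tau,-t}(x',y').\tag{2.2}$$
Given $\theta_t$, the last sum has the law of $\theta_\tau(x'-y)$.

Finally, the quadratic variation of the martingale $\langle\eta(s,\cdot),P_{\tau-s}\varphi\rangle$ gives
$$\operatorname{Var}\langle\eta(\tau,\cdot),\varphi\rangle\le\beta\int_0^\tau\sum_y\mathbb E\big[\eta(s,y)^2+\eta(s,y+1)^2\big]\big(\nabla P_{\tau-s}\varphi(y)\big)^2ds,\qquad \beta<\tfrac12,\tag{2.3}$$
where $\nabla$ is the forward difference. In Definition 2.1, the energy crossing a bond is $(1-B)\eta(y)-B\eta(y+1)$, so one may take $\beta=\mathbb EB^2$. For the harmonic flow, $\beta=\lim_{\epsilon\to0}\frac a{2\epsilon}\mathbb EU^2=\frac1{2(a+1)}$.

## 3. Main result

### 3.1. Statement

Define
$$f(v)=\frac{v^2}2+\frac{1-\alpha^2}{24\alpha^2}\,v^4+\Big(\frac{\alpha^4-1}{80\alpha^4}+\frac{\alpha+1}{24\alpha^2}\Big)v^6 .$$

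**Theorem 3.1.** *Consider the KMP model with any $\alpha>0$, and fix $\delta>0$. Let $t\to\infty$ with $x/t^{3/4}\to\infty$ and $x\le t^{15/17-\delta}$. Then, for all $s\in\mathbb R$,*
$$\mathbb P\left(\frac{\log\big(\sqrt t\,\eta(t,x)\big)+tf(x/t)}{\big(x^4/(2\alpha^2t^3)\big)^{1/3}}\le s\right)\longrightarrow F_{\rm GUE}(s).$$
*The same holds with $\sqrt t\,\eta(t,x)$ replaced by $\frac txQ(t,x)$.*

**Theorem 3.2.** *For any $B$ as in Definition 2.1, the statement about $Q(t,x)$ holds when $x/t^{3/4}\to\infty$ and $x\le t^{6/7-\delta}$.*

*Proof of both theorems.* The statements about $Q$ are Proposition 6.3. The statement about $\eta$ is Proposition 6.4, since $\log(\lambda^2\sqrt t)=o(\sigma)$. ∎

**Remark 3.3.** The sixth order term of $f$ dominates the fluctuations when $x\gg t^{6/7}$. Its part $\frac{\alpha+1}{24\alpha^2}v^6$ is absent from $I_\alpha$. Thus Theorem 3.1 extends past the point where the KMP model and the solvable model with the same $\alpha$ separate.

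**Remark 3.4.** By [ACQ], our constants match the large time behaviour of the KPZ equation with noise variance $1/\alpha$. The variance stated in [BCa] is $1/(2\alpha)$. We believe this to be a normalization slip, since the formula of [DDP] also gives $1/\alpha$ for the brick-wall variant of the model. We do not use the convergence theorem of [BCa].

### 3.2. Further directions

We do not expect the exponent $15/17$ to be optimal. It arises because we determine the harmonic parameter only up to an error of about $\lambda^3$, which moves the centering by $\lambda^7t$. The rest of the range $x\ll t$, the case $x=vt$, and multipoint limits are not treated here.

### 3.3. Notations

All limits are taken along a sequence $(t,x)$ with $\sigma\to\infty$, and "w.h.p." means with probability tending to one. After decreasing $\delta$ to a value below $1/4$ and passing to subsequences, we may assume that one of the following regimes holds, up to constant factors.

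| Regime | Law of $B$ | Range | $\gamma_0$ |
|---|---|---|---|
| (A) | arbitrary | $\sigma\le\lambda^{-1+\delta}$ | $\lambda/100$ |
| (B) | Beta | $\lambda^{-1/2}\le\sigma\le\lambda^{-3/2+\delta}$ | $\lambda^{2-\delta}$ |

In both regimes $\log t\asymp\log(1/\lambda)$. We call $\gamma$ *admissible* if $\gamma/\gamma_0$ is a constant in $(0,16]$. Then $\lambda^2=o(\gamma)$ and $\log(\lambda/\gamma)=o(\sigma)$. Set
$$D=\lambda\gamma_0\log^9t,\qquad a_\pm=\alpha-\frac{\alpha(\alpha+1)}2\lambda^2\pm D .$$
Since $D\sigma^2\to0$, the expansion (2.1) gives
$$tI_{a_\pm}(\lambda)=tf(\lambda)+O(\sigma^3D)=tf(\lambda)+o(\sigma).\tag{3.1}$$

We say that $X$ *is Tracy–Widom* if $(\log(X/\lambda)+tf(\lambda))/\sigma\Rightarrow\chi$. We write $X\preceq Y$ if $X\le Ye^{o(\sigma)}$ w.h.p. A variable lying between two Tracy–Widom variables for $\preceq$ is Tracy–Widom.

## 4. Comparison of the two flows

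### 4.1. A duality function

For nonnegative functions $\theta,G$ on $\mathbb Z$, let
$$\Phi(\theta,G)=\prod_y\big(1+\theta(y)G(y)\big)^{-a}.$$
It satisfies
$$e^{-a\langle\theta,G\rangle}\le\Phi(\theta,G)\le(1+\langle\theta,G\rangle)^{-a}.\tag{4.1}$$
Euler's integral $\mathbb E((1-U)p+Uq)^{-a}=p^{-(a-\epsilon)}q^{-\epsilon}$ yields
$$\mathbb E[\Phi(\theta,SG)\mid\iota]=\prod_y\big(1+\theta(y)G(y)\big)^{-(a-\epsilon)}\big(1+\theta(y)G(y+\iota)\big)^{-\epsilon}.\tag{4.2}$$
In particular, $\mathbb E\Phi(\theta,SG)=\mathbb E\Phi(S\theta,G)$.

Now let $\theta$ be nonincreasing and $G$ increasing. To the bond $(y,y+1)$ we attach
$$l_i=\log\frac{1+\theta(y)G(y+i)}{1+\theta(y+1)G(y+i)}\quad(i=0,1),\qquad \rho=\frac{l_1+l_0}2,\qquad r=\frac{l_1-l_0}2 .$$
Then $0\le r\le\rho$, and
$$e^{2r}=1+\frac{(\theta(y)-\theta(y+1))\,(G(y+1)-G(y))}{(1+\theta(y)G(y))\,(1+\theta(y+1)G(y+1))}\le\frac{G(y+1)}{G(y)}.\tag{4.3}$$
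A ring of this bond multiplies $1+\theta G$ by $B+(1-B)e^{-l_0}$ at $y$, and by $Be^{l_1}+1-B$ at $y+1$. On average it therefore multiplies $\Phi$ by
$$F=e^{-ar}\,\mathbb E\Big[\big(B^2e^{\rho}+(1-B)^2e^{-\rho}+2B(1-B)\cosh r\big)^{-a}\Big].\tag{4.4}$$
We will see that the difference of the two generators on this bond is $\Phi\Delta_y$, where
$$\Delta_y=F-1+ar.$$

**Lemma 4.1.** *Let $\nu=\alpha-a$. For small $|\nu|$ and $0\le r\le\rho\le1$,*
$$\Delta_y=\frac{\alpha}{2(2\alpha+1)}\big(2\alpha^2r^2-\nu\rho^2\big)+O\big((r^2+|\nu|\rho^2)(|\nu|+\rho)\big)+O(\rho^4).$$
*For the KMP model the last term can be omitted.*

*Proof.* The expectation in (4.4) is analytic in $(a,r,\rho)$. It is even in $r$, and even in $\rho$ by the symmetry of $B$. Its expansion is
$$1-\frac{a\alpha}{2(2\alpha+1)}r^2-\frac{a\nu}{2(2\alpha+1)}\rho^2+O(\rho^4),$$
which gives the first claim.

For the KMP model with $a=\alpha$, substitute $B/(1-B)=e^s$. The expectation becomes a constant times $\int_{\mathbb R}(\cosh(s+\rho)+\cosh r)^{-\alpha}ds$, which does not depend on $\rho$. Hence $F(r,\rho)-F(r,0)$ is $\nu\rho^2$ times an analytic function, and the second claim follows. ∎

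### 4.2. The comparison inequality

Let $\gamma$ be admissible and $a\in\{a_+,a_-\}$. Define a random increasing function $G_0$, independent of the flows, by $G_0(x)=1$ and by the independent ratios
$$\frac{G_0(y)}{G_0(y+1)}\sim\mathrm{Beta}(z_y,a),\qquad z_y=\begin{cases}a/(\lambda+\gamma),&y<x,\\ a/(\lambda-\gamma),&y\ge x.\end{cases}\tag{4.5}$$

**Proposition 4.2.** *For $a=a_\pm$, all large $t$ and all $u>0$,*
$$\pm\Big(\mathbb E\Phi(u\theta_t,G_0)-\mathbb E\Phi(u\theta^a_t,G_0)\Big)\ge-\frac1t .$$

For the proof we first replace $z_y$ by $z:=a/\lambda$ outside $[x-N,x+N)$. Let $G_k$ be the result of applying $k$ independent steps to $G_0$, and let $\xi_j=\log(G_k(j+1)/G_k(j))$. The next two lemmas are uniform in $N$, $\epsilon$ and $k$. The first rests on the Burke property of the Beta RWRE [BRS], which we rederive.

**Lemma 4.3.** *Fix $y$ and write $\xi=\xi_y$. There is a $\sigma$-field $\mathcal G$ with the following properties.*

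1. *The $\xi_j$, $j\ne y$, are $\mathcal G$-measurable. Given $\mathcal G$, each $\log G_k(j)$ is a $1$-Lipschitz function of $\xi$.*
2. *Given $\mathcal G$, the law of $e^{-\xi}$ lies stochastically between $\mathrm{Beta}(z-\kappa,a)$ and $\mathrm{Beta}(z+\kappa,a)$, where $\kappa=2a\gamma/(\lambda^2-\gamma^2)\le z/2$.*

*Proof.* Condition on the signs, and first take $N=0$. Up to a shift of labels, a step has the form
$$G'(j)=(1-U_j)G(j)+U_jG(j+1),\qquad U_j\sim\mathrm{Beta}(e,a-e),\quad e\in\{\epsilon,a-\epsilon\}.$$
Suppose that the ratios of $G$ are i.i.d. $\mathrm{Beta}(z,a)$. The points $G(j)<G'(j)$ cut $[0,G(j+1)]$ in $\mathrm{Dirichlet}(z,e,a-e)$ proportions. Hence the variables
$$\frac{G(j)}{G'(j)}\sim\mathrm{Beta}(z,e),\qquad\frac{G'(j)}{G(j+1)}\sim\mathrm{Beta}(z+e,a-e)$$
are all independent.

Put $X=G(j+1)/G'(j+1)$ and $Y=G'(j)/G(j+1)$. Then $(XY,(1-X)Y,1-Y)$ has the same Dirichlet law. So the ratios $XY$ of $G'$ are i.i.d. $\mathrm{Beta}(z,a)$, and they are independent of the variables $\tilde U_j=(1-X)Y/(1-XY)$. Moreover,
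$$\frac1{G(j+1)}=\frac{\tilde U_j}{G'(j)}+\frac{1-\tilde U_j}{G'(j+1)} .$$
By induction, the ratios of $G_k$ are i.i.d. $\mathrm{Beta}(z,a)$, and $1/G_0=\tilde K(1/G_k)$ for a random Markov kernel $\tilde K$ independent of these ratios.

Let $\mathcal G$ be generated by the signs, $\tilde K$ and the $\xi_j$, $j\neq y$. Put $\hat G=G_k/G_k(y)$ and $A=\tilde K(1/\hat G)$. Then $\partial_\xi\log\hat G(j)\in\{0,1\}$ and $\partial_\xi\log A(i)\in[-1,0]$. Since
$$G_k(j)=\hat G(j)A(x),\qquad G_0(i)=A(x)/A(i),$$
both $\log G_k(j)$ and $\log G_0(i)$ are $1$-Lipschitz in $\xi$. This proves 1.

For general $N$, the law has a density with respect to the case $N=0$, proportional to
$$G_0(x-N)^{z_{x-1}-z}\,G_0(x+N)^{z-z_x}.$$
Its logarithm is $\kappa$-Lipschitz in $\xi$. Comparing likelihood ratios gives 2. ∎

**Lemma 4.4.** *Let $a=a_\pm$ and let $t$ be large. For every deterministic, bounded, nonincreasing $\theta\ge0$ vanishing far to the right, and every $y$,*
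$$\pm\mathbb E\big[\Phi(\theta,G_k)\Delta_y\big]\ge-t^{-4}.$$

*Proof.* Put $L=\log^2t$, $G=G_k$ and $H=-\log\Phi=a\sum_j\log(1+\theta(j)G(j))$. A superscript $0$ denotes the value at $\xi=0$, which is $\mathcal G$-measurable. Lemma 4.3 gives $e^{-\xi}H^0\le H\le e^{\xi}H^0$. It also shows that $\xi/\lambda$ has exponential tails given $\mathcal G$, and that
$$\mathbb E[\xi^2\mid\mathcal G]=\frac{a+1}a\lambda^2+O(\lambda\gamma).\tag{4.6}$$

Let $\mathcal A\in\mathcal G$ be the event that $\xi_j\le\lambda L$ for all $y-1/\lambda\le j<y$, and let $\mathcal B=\{\xi\le\lambda L\}$. We have $\Phi F\le1$, because $\Phi F$ is an average of values of $\Phi$. With (4.3), this gives $|\Phi\Delta_y|\le2+a\xi$. So the complement of $\mathcal A\cap\mathcal B$ contributes $O(e^{-cL})$.

On $\mathcal A\cap\mathcal B$, each of the terms $y$ and $y+1$ of $H$ is at most twice the term $y-1$, which a ring of $(y,y+1)$ leaves unchanged. Hence $\Phi F\le e^{-H/5}$. The event $\{H^0>L\}$ therefore also contributes $O(e^{-cL})$.

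It remains to consider $\mathcal A\cap\mathcal B\cap\{H^0\le L\}$. There $\Phi=\Phi^0(1+O(\lambda L^2))$. For $0\le j\le1/(\lambda L)$, monotonicity of $\theta$ gives
$$\theta(y-j)G(y-j)\ge e^{-2}\,\theta(y)G(y+1).$$
Since $H\le2L$, it follows that $\theta(y)G(y+1)=O(\lambda L^2)$. Put $q=(\theta(y)-\theta(y+1))G^0(y)$. By the definition of $\rho$ and by (4.3),
$$q=O(\lambda L^2),\qquad\rho=q\,\big(1+O(\lambda L^2)\big),\qquad r=\tfrac12q\xi\,\big(1+O(\lambda L^2)\big).$$
Lemma 4.1 and (4.6) now give, on $\mathcal A\cap\{H^0\le L\}$,
$$\mathbb E[\Phi\Delta_y\mathbf 1_{\mathcal B}\mid\mathcal G]=\frac{\alpha\,\Phi^0q^2}{2(2\alpha+1)}\Big(\frac{\alpha(\alpha+1)}2\lambda^2-\nu+\mathcal E\Big).$$
Here $\mathcal E=O(\lambda\gamma+(\lambda^2+D)\lambda L^2)$ in regime (B). In regime (A) there is an additional $O(\lambda^2L^4)$, coming from $\rho^4$. In both cases $\mathcal E=o(D)$. The bracket equals $\pm D+o(D)$, so it has the required sign. ∎

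*Proof of Proposition 4.2.* Fix $t,u,N$ and take $\epsilon=at/n$. By (4.2), one step applied to $G$ multiplies $\Phi(\theta,G)$ on average by
$$\tfrac12\big(e^{-\epsilon X_+}+e^{-\epsilon X_-}\big),\qquad X_\pm=\sum_y\log\frac{1+\theta(y)G(y\pm1)}{1+\theta(y)G(y)} .$$
We have $X_++X_-=2\sum_yr_y$, where $r_y$ is the value of $r$ on the bond $(y,y+1)$. Since $\Phi\le1$ and $\Phi e^{-\epsilon X_\pm}\le1$, the mean change of $\Phi$ is
$$-\frac tn\,a\,\Phi\sum_yr_y+O\big(\epsilon^2(X_+^2+X_-^2)\big).$$

Take $\theta=u\theta_s$ and $G=G_k$, with $s\le t$ and $k\le n$. Then $|X_\pm|\le\sum_y\theta(y)G(y+1)$ is bounded in $L^2$ uniformly in $n$. Indeed, $\mathbb EG_k(y)^2\le C(e^{cy}+e^{Cy})$ with constants depending on $t$, and $\theta_s=\theta_0$ outside an interval whose ends move at rate at most one. The latter fact also shows that running $\theta_s$ for a time $t/n$ changes $\mathbb E\Phi$ by $\frac tn\mathbb E[\Phi\sum_y(F_y-1)]+O(n^{-2})$.

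Telescoping the sequence $\mathbb E\Phi(u\theta_{kt/n},G_{n-k})$ gives
$$\mathbb E\Phi(u\theta_t,G_0)-\mathbb E\Phi(u\theta_0,G_n)=\frac tn\sum_{k=0}^{n-1}\mathbb E\Big[\Big(\Phi\sum_y\Delta_y\Big)(u\theta_{kt/n},G_{n-k-1})\Big]+O(1/n).$$
We have $\Delta_y=0$ unless $\theta_s(y)\ne\theta_s(y+1)$, and the mean number of such bonds is at most $1+2t$. By Lemma 4.4, applied conditionally on $\theta_s$, the right side multiplied by $\pm1$ is at least $-1/t+O(1/n)$.

By (4.2), we may move the $n$ steps from $G_0$ onto $\theta_0$. Finally, let $n\to\infty$ and then $N\to\infty$. Both limits are justified because distant sites contribute uniformly little to $\mathbb E\langle\theta,G_0\rangle$. ∎

## 5. Estimates below the KPZ scale

**Proposition 5.1.** *Let $\tau\to\infty$ and $\sqrt\tau\le j\le\tau^{0.73}$.*

1. *For the flow of Definition 2.1, and for the harmonic flow with $a\to\alpha$, we have $Q(\tau,j)\ge c\,\frac{\sqrt\tau}{j}e^{-j^2/2\tau}$ w.h.p.*
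2. *For the KMP model, $\alpha\sqrt{2\pi\tau}\,e^{j^2/2\tau}\eta(\tau,j)\Rightarrow\mathrm{Gamma}(\alpha)$.*

A local Gamma law of this kind was found for the Beta RWRE in [TLD].

*Proof.* Define $\mu$ by $\sinh\mu=j/\tau$. Then $\mu\le\tau^{-0.27}$ and $\mu j-\tau(\cosh\mu-1)=j^2/2\tau+o(1)$. Put
$$\tilde\eta_s(y)=e^{\mu y-s(\cosh\mu-1)}\eta(s,y),\qquad m(s)=\sup_y\mathbb E\tilde\eta_s(y)^2 .$$
The mean of $\tilde\eta_s$ is the law of the walk with jump rates $e^{\pm\mu}/2$. The function $m$ is locally bounded, since $\eta^2\le\eta$. By (2.3) and Plancherel's formula, for finitely supported $\varphi$,
$$\operatorname{Var}\langle\tilde\eta_s,\varphi\rangle\le2\beta\int_0^sm(s-q)J_\varphi(q)\,dq,\tag{5.1}$$
where
$$J_\varphi(q)=\int_{-\pi}^{\pi}|\hat\varphi(k)|^2\big[2e^\mu(1-\cos k)+(e^\mu-1)^2\big]e^{-2q(1-\cos k)\cosh\mu}\,\frac{dk}{2\pi}.$$
For $q\le\tau$, the bound $\mu^2\le\tau^{-0.54}$ gives
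$$J_\varphi(q)\le\frac{C\|\varphi\|_1^2}{(1+q)^{1.04}},\qquad\int_0^\tau J_\varphi\le e^\mu\|\varphi\|_2^2+o(1)\|\varphi\|_1^2 .\tag{5.2}$$

Write $J$ for $J_\varphi$ when $\varphi$ is the indicator of a point. Then
$$m(s)\le \frac C{1+s}+2\beta\int_0^sJ(q)\,m(s-q)\,dq.$$
By (5.2) and Hölder's inequality, $\int_0^sJ(q)\frac{q}{s_0+s-q}dq\to0$ as $s_0\to\infty$, uniformly in $s\le\tau$. Since $2\beta<1$, a large constant $s_0$ therefore satisfies
$$2\beta\int_0^sJ(q)\frac{s_0+s}{s_0+s-q}\,dq\le1-c .$$
Taking the supremum of $(s_0+s)m(s)$ over $s\le\tau$ yields $m(s)\le C/(1+s)$. The same argument applies when $\mu=0$. Splitting (5.1) at $q=\tau/2$, we obtain
$$\operatorname{Var}\langle\tilde\eta_\tau,\varphi\rangle\le\frac C\tau\big(\|\varphi\|_2^2+o(1)\|\varphi\|_1^2\big).\tag{5.3}$$

For 1, take $\varphi=\mathbf 1_{[j,j+1/\mu]}$. The mean of $\langle\tilde\eta_\tau,\varphi\rangle$ is of order $1/(\mu\sqrt\tau)$. By (5.3), its variance is negligible compared with the square of the mean.

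For 2, fix $n$ and write $\eta(\tau,j)=\langle\eta(\tau-n,\cdot),G\rangle$, where $G=K_{\tau-n,\tau}(\cdot,j)$ is independent of $\eta(\tau-n,\cdot)$. Given $G$, the variable $\sqrt{2\pi\tau}\,e^{j^2/2\tau}\eta(\tau,j)$ has mean $\|G\|_1+o(1)$. By (5.3), its variance is at most $C\|G\|_2^2+o(1)$. The bound on $m$ for $\mu=0$ gives
$$\mathbb E\|G\|_2^2=\sum_y\mathbb E\eta(n,y)^2\le Cn^{-1/3}+\sum_{|y|>n^{2/3}}p_n(y)\xrightarrow[n\to\infty]{}0 .$$
Let $(\Gamma_y)$ be i.i.d. $\mathrm{Gamma}(\alpha)$ variables independent of $G$. By stationarity, $\langle\Gamma,G\rangle\sim\mathrm{Gamma}(\alpha)$. Given $G$, this variable has mean $\alpha\|G\|_1$ and variance $\alpha\|G\|_2^2$. Hence $\alpha\|G\|_1\Rightarrow\mathrm{Gamma}(\alpha)$ as $n\to\infty$, which proves 2. ∎

## 6. Removal of the smoothing

### 6.1. The energy to the right of a site

For admissible $\gamma$, let
$$w_\gamma(y)=e^{\lambda(y-x)-\gamma|y-x|},\qquad M_\gamma=\max_y\theta_t(y)w_\gamma(y).$$
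Define $M^a_\gamma$ in the same way from $\theta^a_t$, with $a=a_\pm$. Set
$$\ell=\log^2\sigma,\qquad R=\lceil\ell\sigma/\gamma_0\rceil,\qquad\tau\sim\ell^3\sigma/\gamma_0^2\quad\text{with }\lambda\tau\in\mathbb Z.\tag{6.1}$$
Then $R^2/\tau$ and $\lambda^4\tau$ are $o(\sigma)$, while $R=o(\lambda\tau)$ and $\tau=o(t)$.

The arguments of this subsection are run first in regime (A) and then in regime (B). In regime (B) we may therefore use Proposition 6.3 for regime (A).

**Lemma 6.1.** *For either flow, suppose that $M_{\gamma/2}\le M_\gamma e^{o(\ell\sigma)}$ w.h.p. Then*
$$M_\gamma\preceq e^{\tau f(\lambda)}\,\theta_{t+\tau}(x+\lambda\tau).$$

*Proof.* We first claim that $\theta_\tau(j)\succeq e^{-j^2/2\tau}$, uniformly for $|j-\lambda\tau|\le R$. In regime (A) this is part 1 of Proposition 5.1. In regime (B), the quantity $(\lambda^4\tau)^{1/3}$ tends to infinity and is at most $\lambda^{-1/2}$, so $(\tau,j)$ belongs to regime (A). The claim then follows from Proposition 2.3 or 6.3, because $\lambda^4\tau$ and $\log\lambda$ are $o(\sigma)$.

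Let $y$ attain $M_\gamma$. Then $M_{\gamma/2}\ge M_\gamma e^{\gamma|y-x|/2}$, so $|y-x|\le R$ w.h.p. For $j=x+\lambda\tau-y$ we have
$$j^2/2\tau=\tau f(\lambda)-\lambda(y-x)+o(\sigma).$$
Now apply (2.2) and the claim. ∎

**Lemma 6.2.** *For every admissible $\gamma$, the variable $M^a_\gamma$ is Tracy–Widom.*

*Proof.* We first show that, for every admissible $\gamma$,
$$M^a_\gamma\le\lambda e^{-tf(\lambda)+C\sigma\log\sigma}\quad\text{w.h.p.}\tag{6.2}$$
We have $\mathbb E\theta^a_t(y)\le e^{-\lambda y+t(\cosh\lambda-1)}$. So the sum of $\theta^a_tw_\gamma$ over $|y-x|\ge x/2$ has mean at most $C\gamma^{-1}e^{-tf(\lambda)+C\sigma^3-\gamma x/2}$. This is negligible, since $\gamma x\ge c\sigma^3/\lambda$.

For the other sites, monotonicity allows us to consider only $y=x+i\lceil1/\lambda\rceil$ with $i\in\mathbb Z$. By convexity,
$$tI_a(y/t)\ge tI_a(\lambda)+\lambda(y-x)-C\lambda^3|y-x|.$$
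The tail bound of Proposition 2.3 then gives
$$\mathbb P\big(\theta^a_t(y)w_\gamma(y)>\lambda e^{-tI_a(\lambda)+\sigma s}\big)\le Ce^{-cs-c\gamma|i|/(\lambda\sigma)} .$$
The sum over $i$ is at most $C(\lambda\sigma/\gamma)e^{-cs}\le C\sigma^3e^{-cs}$. Together with (3.1), this proves (6.2).

Now $M^a_\gamma\ge\theta^a_t(x)$, and the latter is Tracy–Widom by Proposition 2.3 and (3.1). With (6.2) for $\gamma/2$, this verifies the hypothesis of Lemma 6.1. The upper bound in that lemma is also Tracy–Widom, by Proposition 2.3. ∎

**Proposition 6.3.** *In both regimes, $Q(t,x)$ is Tracy–Widom.*

*Proof.* The increments of $\log G_0$ in (4.5) have mean $\lambda\pm\gamma+O(\lambda^2)$ and variance $O(\lambda^2)$. Kolmogorov's inequality on dyadic blocks shows that
$$e^{-1}w_{2\gamma}\le G_0\le e\,w_{\gamma/2}$$
with probability $1-O(\lambda^2/\gamma)$. Since $\theta_t$ is nonincreasing, on this event
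$$c\lambda^{-1}M_{2\gamma}\le\langle\theta_t,G_0\rangle\le C\gamma^{-1}M_{\gamma/4}.$$
Thus, for both flows,
$$M_{2\gamma}\preceq\lambda\langle\theta_t,G_0\rangle\preceq M_{\gamma/4}.\tag{6.3}$$

Take $\gamma\le4\gamma_0$ and $u=e^{tf(\lambda)-\sigma s}$. By Lemma 6.2, (6.3) and (4.1), we have $\mathbb E\Phi(u\theta^a_t,G_0)\to F_{\rm GUE}(s)$ for $a=a_\pm$. Proposition 4.2, combined again with (4.1) and (6.3), gives for all $s$
$$\liminf\mathbb P(uM_{2\gamma}\le\lambda)\ge F_{\rm GUE}(s),\qquad\limsup\mathbb P(uM_{\gamma/4}\le\lambda)\le F_{\rm GUE}(s).$$
Varying $\gamma$, we find that $M_{\gamma_0}$ and $M_{\gamma_0/2}$ are Tracy–Widom.

The inequality $\theta_t(x)\le M_{\gamma_0}$ bounds $\theta_t(x)$ from above by a Tracy–Widom variable. The preceding argument also applies at $(t-\tau,x-\lambda\tau)$. Lemma 6.1 at that point bounds $\theta_t(x)$ from below by a Tracy–Widom variable. We conclude using $\theta_t(x)\overset d=Q(t,x)$. ∎

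### 6.2. The energy of one site

**Proposition 6.4.** *For the KMP model, $\eta(t,x)/\lambda$ is Tracy–Widom in both regimes.*

*Proof. Lower bound.* Define $R$ and $\tau$ by (6.1) with $\lambda$ in place of $\gamma_0$. Then $\tau\le\lambda^{-3.6}$, so Proposition 5.1 applies to $j\sim\lambda\tau$. Put $(t_1,x_1)=(t-\tau,x-\lambda\tau)$. Since $\lambda R\gg\sigma$, Proposition 6.3 at $x_1$ and at $x_1+R$ shows that
$$\sum_{x_1\le y<x_1+R}\eta(t_1,y)\ge\tfrac12Q(t_1,x_1)\quad\text{w.h.p.}$$
Uniformly over these $y$, part 2 of Proposition 5.1 gives $K_{t_1,t}(y,x)\succeq\lambda e^{-\tau f(\lambda)}$. This kernel is independent of $\eta(t_1,\cdot)$. By Markov's inequality, the sites where the bound fails carry at most half of the above sum w.h.p. Hence
$$\eta(t,x)/\lambda\succeq e^{-\tau f(\lambda)}Q(t_1,x_1),$$
and the right side is Tracy–Widom.

*Upper bound.* If $\sigma\ge\log^2t$, then $\eta(t,x)/\lambda\preceq Q(t,x)$, which suffices. Otherwise take $\tau=\lambda^{-2}$ and $t_1=t-\tau$. By the conditional Markov inequality,
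$$\eta(t,x)\preceq\sum_y\eta(t_1,y)\,p_\tau(x-y).$$
Split the sum at $y_1=\lfloor x-\sigma^{7/8}/\lambda\rfloor$ and $y_2=\lfloor x-\sigma^{13/8}/\lambda\rfloor$.

- The part $y\ge y_1$ is at most $C\lambda Q(t_1,y_1)$. The variable $Q(t_1,y_1)$ is Tracy–Widom, because $\lambda(x-y_1)=o(\sigma)$.
- The part $y_2\le y<y_1$ is at most $C\lambda e^{-c\sigma^{7/4}}Q(t_1,y_2)$. By Proposition 6.3, this is w.h.p. at most $\lambda^2\exp(-tf(\lambda)+C\sigma^{13/8}-c\sigma^{7/4})$.
- Since $p_{t_1}(y)\le Ct^{-1/2}e^{-\lambda y+t(\cosh\lambda-1)}$, the part $y<y_2$ has mean at most $\lambda^2\exp(-tf(\lambda)+C\sigma^3-c\sigma^{13/4})$.

The last two parts are negligible compared with the bound on the first. ∎

## Appendix A. Asymptotics of the harmonic flow

We prove Proposition 2.3. The relevant critical point is of order $1/\lambda$, whereas the contours of [BCo, Kor] require a critical point below $1/2$. We therefore begin by deriving a determinant formula on a large contour. Contour integrals are taken with respect to $dz/2\pi\mathbf i$.

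### A.1. Moments

Let $Z=\theta^a_t(x)$. Before the limit $\epsilon\to0$, condition on the signs, with $n_\pm$ steps of sign $\pm1$. Up to a shift, $Z$ is then a Beta polymer partition function with a time-dependent parameter. The moment formula of [BCo], in the inhomogeneous form of [Kor, §1.3], states that
$$\mathbb EZ^n=\oint\cdots\oint\prod_{i<j}\frac{z_i-z_j}{z_i-z_j-1}\prod_{j=1}^n\phi(z_j),\tag{A.1}$$
with
$$\phi(z)=\frac1z\Big(\frac z{z+a}\Big)^x\Big(\frac{z+\epsilon}z\Big)^{n_-}\Big(\frac{z+a-\epsilon}{z+a}\Big)^{n_+}.$$
The contours surround $0$ but not $-a$. For $i<j$, the contour of $z_i$ surrounds that of $z_j$ shifted by $1$. Letting $\epsilon\to0$, we see that (A.1) holds for the harmonic flow with
$$\phi(z)=\frac1z\Big(\frac z{z+a}\Big)^x\exp\Big(\frac{ta^2}{2z(z+a)}\Big).$$

Define
$$h(z)=x\log\frac{\Gamma(z)}{\Gamma(z+a)}-\frac{ta}2\Psi(z)+tI_a(\lambda)z .$$
Then $h'=t(\Lambda_a(\Psi)-\lambda\Psi+I_a(\lambda))$ has a double zero at a point $z_c\sim a/\lambda$. By Stirling's formula, $h'(z_c\zeta)/(\sigma^3z_c^2)\to(1-1/\zeta)^2$ locally uniformly on $\operatorname{Re}\zeta>0$. By the maximum principle, the convergence survives division by $(\zeta-1)^2$. Thus
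$$h'(z)=\sigma^3(z-z_c)^2\,(z_c/z)^2\,(1+o(1)),\tag{A.2}$$
uniformly for $z/z_c$ in compact subsets of the right half-plane.

### A.2. A Fredholm determinant on a large contour

Let $\omega=2\pi/7$. Let $\mathcal C$ be the positively oriented rhombus with real vertices $-a/2$ and $z_c-1/\sigma$, whose sides make the angle $\omega$ with the real axis. Let $\mathcal W$ be the wedge obtained by extending its two left sides to infinity.

The curves $\mathcal C$ and $\mathcal C+1$ cross at two points. Let $\mathcal C^{\rm in}$ and $\mathcal C^{\rm out}$ be the versions of $\mathcal C$ that avoid these points along inner, respectively outer, half-circles of radius $1/10$. Call $z$ *short* if $z+1$ lies inside $\mathcal C$, and *long* otherwise. Put $\mathcal C(z)=\mathcal C^{\rm out}$ for short $z$, and $\mathcal C(z)=\mathcal C^{\rm in}$ for long $z$.

**Lemma A.1.** *We have $\mathbb Ee^{-uZ}=\det(I+\mathcal K)$, a Fredholm series on $\mathcal C^{\rm in}\cup\mathcal C^{\rm out}$ with kernel*
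$$\mathcal K(v,v')=\mathbf 1_{v'\in\mathcal C(v)}\sum_m\frac{(-u)^m\,\phi(v)\phi(v+1)\cdots\phi(v+m-1)}{v+m-v'} .$$
*The sum is reduced to $m=1$ for short $v$, and runs over all $m\ge1$ for long $v$.*

*Proof.* By construction, the denominators are bounded away from zero. Since $Z\le1$ and $\phi(v+m)=O(1/m)$, both sides are entire in $u$. It suffices to compare Taylor coefficients. These are integrals over compact contours, so we may replace $\phi$ by $\phi(z)e^{-\varepsilon z}$ in (A.1) and in $\mathcal K$, and let $\varepsilon\downarrow0$ at the end.

Since $\mathcal W+1$ lies inside $\mathcal W$, all contours in (A.1) can now be opened to $\mathcal W$, starting with the outermost. By Cauchy's determinant, the symmetrization of the product over $i<j$ is $\det[1/(1+z_i-z_j)]$, as in [BoC]. The generating series of the moments is therefore $\det(I+T)$ on $\mathcal W$, where
$$T(z,z')=\frac{u\phi(z)}{z'-z-1}.$$

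Let $\Omega(z)$ be the region inside $\mathcal W$ and outside $\mathcal C(z)$. Then $\mathcal W=\mathcal C(z)+\partial\Omega(z)$ as oriented chains. In the cyclic integral $\operatorname{Tr}T^n=\int\prod_iT(z_i,z_{i+1})$, split the integration of each $z_{i+1}$ into the parts $\mathcal C(z_i)$ and $\partial\Omega(z_i)$.

Every $z'$ in the closure of $\Omega(z)$ is long, and $z'+1$ lies in the interior of $\Omega(z')$. So the contours of the next variable $z''$ do not depend on $z'$, and $T(z',z'')$ is holomorphic in $z'\in\Omega(z)$. Moreover, $z+1\in\Omega(z)$ exactly when $z$ is long. Cauchy's formula gives
$$\int_{z'\in\partial\Omega(z)}T(z,z')\,T(z',z'')=\mathbf 1_{z\text{ long}}\;u\phi(z)\,T(z+1,z'').$$

We use this identity to integrate out every variable lying on some $\partial\Omega$. The term in which all variables are of this type is a multiple of $\int_{\partial\Omega}\phi(z)\cdots\phi(z+n-1)$, which vanishes. In the other terms, a run of $m-1$ such variables produces $(-1)^{m-1}$ times the $m$-th term of $\mathcal K$. Hence
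$$\sum_{n\ge1}\frac{(-1)^{n-1}}n\operatorname{Tr}T^n=\sum_{n\ge1}\frac{(-1)^{n-1}}n\operatorname{Tr}\mathcal K^n$$
as formal series in $u$, and the two determinants agree. ∎

### A.3. Steepest descent

Take $u=z_ce^{tI_a(\lambda)-\sigma s}$, with $s$ bounded below. Put $\tilde v=\sigma(v-z_c)$ and
$$E(z)=e^{h(z)-\sigma sz}\,\frac{z_c^{\,z}}{\Gamma(z)},\qquad\text{so that}\qquad u\phi(z)=\frac{E(z+1)}{E(z)} .$$
For long $v$, let $d=z_c+1/\sigma$ if this number is at distance at least $1/\sigma$ from $\operatorname{Re}v+\mathbb Z$. Otherwise let $d=z_c+3/\sigma$. For $v'\in\mathcal C(v)$, the residue theorem gives
$$\mathcal K(v,v')=\sum_{1\le m<d-\operatorname{Re}v}\frac{(-1)^mE(v+m)}{E(v)(v+m-v')}-\int_{w\in d+\mathbf i\mathbb R}\frac{\pi}{\sin\pi(w-v)}\,\frac{E(w)}{E(v)(w-v')} .\tag{A.3}$$
The contour can be closed to the right because of the factor $1/(\Gamma(w)\sin\pi(w-v))$.

We need four estimates. By symmetry, we work in the upper half-plane.

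**(a)** *For long $v$, we have $\operatorname{Re}(h(v)-h(z_c))\ge c|\tilde v|^3-C$.*

By (A.2), the derivative of $h$ along the upper right side has argument $\pi-3\omega-2\arg z+o(1)+O(1/|\tilde z|)$. Since $0\le\arg z\le\omega+o(1)$, the main term lies in $[-3\pi/7,\pi/7]$ up to $o(1)$. Integrating gives the bound on that side. The other long points are within $O(1)$ of the top vertex, where $|h'|=O(\sigma^3z_c^2)$, so the bound extends to them.

**(b)** *If $v$ is long and $|v-z_c|\ge1/2$, then $\operatorname{Re}h'\le-c\sigma|\tilde v|^2$ on the horizontal segment from $v$ to the line $\operatorname{Re}z=d$.*

By (A.2), $\arg h'(z)$ is, up to $o(1)$, twice the angle under which $[0,z_c]$ is seen from $z$. On these segments that angle lies in $[\omega,\pi-\omega]$ up to $o(1)$. Moreover $\cos2\omega<0$ and $|z-z_c|\ge c|v-z_c|$.

**(c)** *For short $v$, we have $|u\phi(v)|\le e^{-\sigma s-c\sigma|\tilde v|^2}$.*

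Here $\sigma|\tilde v|^2\asymp\lambda^2t\gg\log z_c$. On the upper left side, $|v/(v+a)|\le1$, and $v(v+a)=(v+a/2)^2-a^2/4$ has argument in $[2\omega,\pi]$. Hence
$$|u\phi(v)|\le Cz_c\exp\Big(\lambda^2t-\sigma s-\frac{ct}{1+|v|^2}\Big).$$
This suffices for $|v|\le\varepsilon_0z_c$ with $\varepsilon_0$ small. For larger $|v|$, the argument of (b) applies on $[v,v+1]$.

**(d)** *On the line $w=d+\mathbf iy$, we have $\operatorname{Re}(h(w)-h(z_c))\le C$.*

By (A.2), $h(d)-h(z_c)=O(1)$, $h''(d)>0$ and $h^{(4)}(d)\sim-12\sigma^3/z_c$. For $|y|\le\varepsilon_0z_c$ with $\varepsilon_0$ small,
$$\operatorname{Re}h(w)-h(d)=-\tfrac12h''(d)y^2+\tfrac1{24}h^{(4)}(d)y^4+O(\sigma^3y^6/z_c^3)\le0 .$$
For $Y=|y|/z_c\ge\varepsilon_0$, Stirling's formula gives, uniformly in $Y$,
$$\operatorname{Re}(h(w)-h(z_c))=\sigma^3z_c^3\Big(\frac{Y^2}{1+Y^2}-\log(1+Y^2)\Big)(1+o(1))<0 .$$

We now bound the kernel. The logarithmic derivative of $z_c^{\,z}/\Gamma(z)$ is $\log z_c-\psi(z)$. It is $o(1)$ near $z_c$, and bounded between the long points and the line. On the line, its imaginary part is less than $2$ in modulus. By the choice of $d$,
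$$\Big|\frac\pi{\sin\pi(w-v)}\Big|\le\frac{C(1+|\tilde v|)\,e^{\pi|v-z_c|-2|\operatorname{Im}w|}}{|w-v|},\qquad\int\frac{|dw|}{|w-v||w-v'|}\le C\sigma .$$
So (a) and (d) control the integral in (A.3). The finite sum is empty when $|v-z_c|<1/2$, and is controlled by (b) otherwise. Together with (c), we obtain for all $v,v'$
$$\sigma^{-1}|\mathcal K(v,v')|\le Ce^{-s-c|\tilde v|^2}.\tag{A.4}$$

For fixed $s,\tilde v,\tilde v'$, dominated convergence and (A.2) give
$$\sigma^{-1}\mathcal K(v,v')\longrightarrow-\int_{\tilde w\in1+\mathbf i\mathbb R}\frac{e^{\tilde w^3/3-s\tilde w}}{e^{\tilde v^3/3-s\tilde v}}\,\frac1{(\tilde w-\tilde v)(\tilde w-\tilde v')} .$$
The limiting contour consists of the two rays from $-1$ at angles $\pm5\pi/7$, oriented upwards. Write $1/(\tilde w-\tilde v)=\int_0^\infty e^{-r(\tilde w-\tilde v)}dr$ and exchange the two factors of the resulting product of operators. This identifies the Fredholm determinant of the limit as $\det(I-K_{\rm Ai})_{L^2(s,\infty)}=F_{\rm GUE}(s)$.

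By (A.4) and Hadamard's inequality, $\mathbb Ee^{-uZ}\to F_{\rm GUE}(s)$ for every $s$, and $1-\mathbb Ee^{-uZ}\le Ce^{-s}$ for $s\ge0$. Since $\sigma\to\infty$ and $z_c\sim a/\lambda$, these two facts give the two assertions of Proposition 2.3. ∎
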